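# A simply connected variety in characteristic $p$ with a nontrivial stratified bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gieseker conjectured, and Esnault and Mehta proved, that on a simply connected smooth projective variety in characteristic $p$ every $\mathcal O$-coherent module over Grothendieck's differential operators is trivial. Esnault asked whether the same holds for quasi-projective varieties. We show that it fails over every algebraically closed field of positive characteristic, already in rank two. The counterexample is built from an explicit family of shtukas over a complete curve. We also prove that a normal variety satisfies the Künneth formula for the étale fundamental group, against all smooth varieties, if and only if it has no nonconstant regular function.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a smooth $k$-variety. A *stratified bundle* on $X$ is a vector bundle on the infinitesimal site of $X$, or equivalently an $\mathcal O_X$-coherent module over the full ring of differential operators. By a theorem of Katz [Gi, Thm. 1.3], it is the same as a sequence of vector bundles $E_0,E_1,\dots$ with isomorphisms $F^*E_{n+1}\cong E_n$, where $F$ is the Frobenius.

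A basic problem is whether the infinitesimal site is controlled by the étale topology. Ogus [Og] showed that $H^i(X_{\inf},\mathcal O)\cong H^i_{\text{ét}}(X,\mathbb F_p)\otimes k$ when $X$ is proper. Mundinger [Mu] showed, for every smooth $X$, that twistings of the infinitesimal site are classified by $H^2(X,\mathbb Z_p(1))$. The nonabelian form of the problem is the following analogue of the Malcev–Grothendieck theorem.

> **Question** (Esnault [Es, Question 3.2(ii)]; Question (i) of [ES]). Let $X$ be a smooth quasi-projective variety with $\pi_1^{\text{ét}}(X)=1$. Is every stratified bundle on $X$ trivial?

All previous results that I know of are affirmative.

* For projective $X$ this is Gieseker's conjecture [Gi], proved by Esnault and Mehta [EM]. For relative versions see Sun and Zhang [SZ].
* Esnault and Srinivas [ES] proved it when $k=\overline{\mathbb F}_p$ and $X$ has a normal projective compactification with boundary of codimension at least two.
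* Langer and Zhang [LZ] proved the analogous statement for all normal proper varieties.
* Kindler [Ki] proved it, without properness, for regular singular stratified bundles with abelian monodromy. This includes all stratified bundles of rank one.

We answer the question in the negative.

**Theorem A.** *Over every algebraically closed field $k$ of characteristic $p>0$ there is a smooth quasi-projective variety $X$ of dimension $10$ such that:*

1. *$\pi_1^{\text{ét}}(X)=1$;*
2. *$X$ carries a stratified bundle of rank two whose underlying vector bundle is nontrivial;*
3. *$\varprojlim_F H^1(X,\mathcal O_X)$ is infinite-dimensional.*

By Kindler's theorem, rank two is the least possible. Products with projective spaces give examples in every dimension at least $10$. The group in (3) is $H^1(X_{\inf},\mathcal O)$, by the formula $R\Gamma(X_{\inf},\mathcal O)=R\varprojlim_F R\Gamma(X,\mathcal O)$ of [Mu, §3.1]. So Ogus's comparison fails even for simply connected varieties.

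Our bundle is unipotent, and by [Ki] it is not regular singular. The variant of the question for tame fundamental groups and regular singular bundles is not decided here.

To control nonabelian wild covers we prove a second theorem. For proper $V$ the Künneth formula is due to Grothendieck [SGA1, X.1.7].

**Theorem B.** *For a normal $k$-variety $V$ the following are equivalent:*

1. *$H^0(V,\mathcal O_V)=k$;*
2. *$\pi_1^{\text{ét}}(V\times Y)\to\pi_1^{\text{ét}}(V)\times\pi_1^{\text{ét}}(Y)$ is an isomorphism for every smooth $k$-variety $Y$.*

### The idea

Frobenius-fixed classes in $H^1(X,\mathcal O)$ give étale covers. Infinitely Frobenius-divisible classes give stratified bundles. In a finite-dimensional space, the divisible classes are spanned by the fixed ones. In contrast, on a suitable localization of $k[t]$, the operator "apply Frobenius to the coefficients and divide by $t-u$" is bijective and has no nonzero fixed vector.

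In §§2–4 we realize such an operator inside $H^1(V,\mathcal O)$, for a fivefold $V$ with only constant functions and with $\pi_1(V)^{\rm ab}$ finite. By Theorem B, proved in §5, a smooth model of the symmetric square of $V$ has finite fundamental group. Its universal cover is $X$.

The passage from Frobenius modules to unipotent group schemes is that of Drinfeld [Dr] and Anderson [An]. The family in §2 is modelled on the $\mathcal D$-elliptic sheaves of [LRS] and on the Frobenius-periodic bundles of Laszlo [La] and Brenner–Kaid [BK]. The argument in §5 is in the spirit of the Deligne–Laumon semicontinuity theorem [Lau]. No results of these papers are needed below. That symmetric squares abelianize fundamental groups is a classical idea.

### Conventions

Varieties are integral, and $\pi_1$ is the étale fundamental group. We write $\doteq$ for equality up to a factor in $k^\times$. We use four standard facts.

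* **(S1)** Removing a closed subset of codimension at least two from a smooth variety does not change $H^0(\mathcal O)$ or $\pi_1$, and restriction is injective on $H^1(\mathcal O)$.
* **(S2)** If $H^0(Z,\mathcal O)=k$, then $H^1_{\text{ét}}(Z,\mathbb Z/p)=H^1(Z,\mathcal O)^{F=1}$.
* **(S3)** A vector bundle $E$ with an isomorphism $F^{n*}E\cong E$, $n\geq 1$, acquires a basis of fixed sections on a finite étale cover [LS].
* **(S4)** For a $p$-linear operator $F$ on a $k$-vector space $H$, the map $k\otimes_{\mathbb F_p}H^{F=1}\to H$ is injective.

## 2. A family of shtukas over a complete curve

Fix a power $q\ge4$ of $p$ and distinct $a_1,\dots,a_4\in\mathbb F_q$. Let $B$ be the smooth projective $k$-curve
$$y^{q+1}=\frac{(z-a_1)(z-a_2)}{(z-a_3)(z-a_4)} .$$
It is a Galois cover of the $z$-line with group $\Gamma=\mu_{q+1}(k)$. It is totally ramified over the $a_i$ and unramified elsewhere. Let $b_i$ be the point over $a_i$, and let $y_i$ be a uniformizer at $b_i$.

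Let $T=\mathbb P^1_{\mathbb F_p}$, with coordinate $t$. Products with $T$ and its open subschemes are taken over $\mathbb F_p$. Put $\sigma=F_B\times\mathrm{id}_T$, where $F_B$ is the absolute Frobenius. Let $\rho$ be the power of $\sigma$ that raises elements of $k(B)$ to the $q$-th power. Both $\sigma$ and $\rho$ fix $t$.

Write $[v,w]$ for the determinant of two vectors of length two. Put
$$v_1=(1,0),\quad v_2=(1,1),\quad v_3=(0,1),\quad v_4=(1,t),$$
$$c_1=1-t,\quad c_2=t,\quad c_3=t^2-t,\quad c_4=-1 .$$
Define nilpotent matrices $N_i$ by $N_iw=c_i[v_i,w]\,v_i$, and set
$$\phi=\sum_{i=1}^4\frac{N_i}{z-a_i}=\frac{N_1}{z-a_1}+\phi_1(z).$$
With $\lambda_j=(a_1-a_j)^{-1}$ one computes
$$r:=[v_1,\phi_1(a_1)v_1]=-t\big(\lambda_2-\lambda_3+(\lambda_3-\lambda_4)t\big)\doteq t(t-\theta).$$
This defines $\theta\in\mathbb F_q$. We have $\theta\ne0,1$, because the $\lambda_j$ are distinct.

**Lemma 2.1.**

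(a) *$\phi$ vanishes to order at least two at $z=\infty$.*

(b) *$\det\phi\doteq t(t-1)(t-\theta)/\prod_i(z-a_i)$.*

(c) *$\phi\cdot\rho(\phi)$ vanishes at $t=0$ and $t=1$, and has degree at most $3$ in $t$.*

(d) *For every $n\geq 0$, the product $\phi\cdot\rho(\phi)\cdots\rho^n(\phi)$ is nonzero at $t=\theta$.*

*Proof.* (a) One checks that $\sum c_i\,v_i\otimes v_i=0$. Hence $\sum N_i=0$.

(b) Since $\det N_i=0$, the function $\det\phi$ has at most simple poles at the $a_i$. It vanishes to order at least four at $z=\infty$. So $\det\phi\cdot\prod(z-a_i)$ does not depend on $z$. The residue of $\det\phi$ at $a_1$ is $-\operatorname{tr}(N_1\phi_1(a_1))=-c_1r$.

(c) The matrix $\phi$ has degree two in $t$. Its value at $t=0$, its value at $t=1$ and its $t^2$-coefficient are scalar multiples of $[v_1,\cdot]v_1$, $[v_2,\cdot]v_2$ and $[v_3,\cdot]v_3$ respectively. These are square-zero matrices over $\mathbb F_p$.

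(d) At $t=\theta$, the matrix $\phi$ is nonzero and nilpotent. Its kernel and image are therefore the same line $\ell(z)\in\mathbb P^1(\mathbb F_q(z))$. This line is spanned by $v_1$ at $z=a_1$ and by $v_2$ at $z=a_2$, so $\ell$ is a nonconstant map. The kernel and image of $\rho^i(\phi)$ are $\ell(z^{q^i})$. These maps have distinct degrees, so consecutive lines are distinct and the product is nonzero. ∎

The following piece of semilinear algebra will be used twice.

**Lemma 2.2.** *Let $O$ be an algebra over a field $K$, and let $\varpi\in O$ be a nonzerodivisor with $\bigcap_n\varpi^nO=0$. Let $\varsigma$ be a ring endomorphism of $O$ that preserves $K$, fixes $\varpi$, and is injective on $O/\varpi$. Let $\mu>0$ and $U\in M_2(O)$. Assume that $\det U\in\varpi^{2\mu}O$, and that $U$ is congruent modulo $\varpi$ to a matrix $\bar U\in M_2(K)$ with $\bar U\varsigma(\bar U)\ne0$.*

*If $U'\in GL_l(O)$, and $s$ is a $2\times l$ matrix over $O[1/\varpi]$ with $U\varsigma(s)U'=\varpi^\mu s$, then $s=0$.*

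*Proof.* Suppose $s\neq0$. Scale it by a power of $\varpi$ so that it has entries in $O$ and nonzero reduction $\bar s$. The matrix $\bar U$ has rank one. Let $w\in K^2$ span its image, which is also the kernel of its adjugate.

Multiplying the equation by the adjugate of $U$ gives $\bar U^{\rm adj}\bar s=0$. Hence $\bar s=wx$ for a row vector $x$. Reducing the original equation gives $\bar U\varsigma(w)\varsigma(x)=0$. Since $\bar U\varsigma(w)$ is a nonzero vector in $K^2$, we get $x=0$, a contradiction. ∎

Let $\ell_i\subset\mathcal O^2_{B\times T}$ be the line subbundle generically spanned by $v_i$. For $n\in\mathbb Z^4$ with $\sum n_i=-2$, let $\mathcal L_n$ be the rank two bundle on $B\times T$ that equals $\mathcal O^2$ away from the curves $b_i\times T$ and equals
$$y_i^{n_i}(\ell_i+y_i\mathcal O^2)$$
near $b_i\times T$. It is $\Gamma$-equivariant. Put $n_i'=-1-n_i$, so that $\sum n'_i=-2$, and define
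$$\tau_n(w)=\prod_i(z-a_i)^{-n_i}\cdot\phi\cdot\rho(w).$$

Over $B\times\mathbb A^1$ this is a map $\rho^*\mathcal L_n\to\mathcal L_{n'}$. Over $z=\infty$ this follows from Lemma 2.1(a). At $b_i$, the function $z-a_i$ has order $q+1$, and $N_i$ kills $\ell_i$ and has image in $\ell_i$. So for a local section $w$ of $\mathcal L_n$,
$$\rho(w)\in y_i^{qn_i}(\ell_i+y_i^q\mathcal O^2),\qquad \phi\rho(w)\in y_i^{qn_i-1}(\ell_i+y_i\mathcal O^2),$$
and multiplication by $(z-a_i)^{-n_i}$ lands in $\mathcal L_{n'}$.

The determinant of this map has divisor $\{t(t-1)(t-\theta)=0\}$. This follows from Lemma 2.1(b) and the identity $q(2n_i+1)-(q+1)(2n_i+1)=2n_i'+1$.

From now on take
$$n=(0,-1,1,-2),\qquad n'=(-1,0,-2,1),\qquad \mathcal L=\mathcal L_n,\qquad \tau=\frac{\tau_{n'}\circ\tau_n}{t(t-1)} .$$

**Proposition 2.3.**

(a) *$\tau$ is a $\Gamma$-equivariant map $\rho^{2*}\mathcal L\to\mathcal L(B\times\infty)$ on $B\times T$. Its determinant has divisor $2\{t=\theta\}$.*

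(b) *$\mathcal L|_{b_1\times\mathbb A^1}$ has a basis $e_1,e_2$ with $\tau e_i=(t-\theta)e_i$.*

(c) *$H^1(B\times\mathbb A^1,\mathcal L)^\Gamma$ is a free $k[t]$-module of rank one, with a generator $\alpha$ such that $\tau\alpha=\alpha$.*

(d) *$H^0(B'_{k(t)},\mathcal L)=0$ for every connected finite étale cover $B'\to B$.*

*Proof.* (a) Regularity can be checked in codimension one, where it follows from the discussion above and Lemma 2.1(c). The determinant depends on $t$ through the factor $(t-\theta)^2$, so $\tau/t$ is invertible along $t=\infty$. Equivariance holds because the matrix of $\tau$ has entries in $k(z,t)$.

(b) Near $b_1$, the bundles $\mathcal L_n$ and $\mathcal L_{n'}$ have bases $(v_1,\,y_1v_2)$ and $(y_1^{-1}v_1,\,v_2)$. We have $[v_1,v_2]=1$. In the fibres over $b_1$ one finds
$$\tau_n(v_1)\doteq r\,v_2,\qquad \tau_n(y_1v_2)\doteq c_1\,y_1^{-1}v_1,$$
$$\tau_{n'}(y_1^{-1}v_1)\doteq r\,y_1v_2,\qquad \tau_{n'}(v_2)\doteq c_1v_1 .$$
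Since $c_1r\doteq t(t-1)(t-\theta)$, suitable constant multiples of $v_1$ and $y_1v_2$ form the required basis.

(c) The order of a $\Gamma$-invariant function at $b_i$ is a multiple of $q+1$. So the invariant direct images on $\mathbb P^1_z\times\mathbb A^1$ are
$$\mathcal L_n^\Gamma=\mathcal O(-a_3)v_1\oplus\mathcal O(-a_1-a_3)v_2,\qquad 
\mathcal L_{n'}^\Gamma=\mathcal O(-a_2-a_4)v_1\oplus\mathcal O(-a_4)v_2 .$$
As $|\Gamma|$ is prime to $p$, these compute the invariant cohomology. The group $H^1(\mathbb P^1,\mathcal O(-2))$ is generated by a simple principal part at any one point. Hence both $H^1$'s are free of rank one. As generators take the class $\alpha$ of the principal part $v_2$ at $a_1$, and the class $\alpha'$ of the principal part $v_1$ at $a_2$.

Up to $k^\times$, the class $\tau_n\alpha$ is given by the principal part $c_1v_1/(z-a_1)$ at $a_1$. So $\tau_n\alpha\doteq c_1\alpha'$. Likewise $\tau_{n'}\alpha'\doteq c_2\alpha$. Since $c_1c_2\doteq t(t-1)$, we get $\tau\alpha\doteq\alpha$. Now rescale $\alpha$ by a constant.

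(d) The operator $\tau$ acts injectively on the finite-dimensional $k(t)$-space $H=H^0(B'_{k(t)},\mathcal L)$. Let $b\in B'$ lie over $b_1$. If a nonzero $s\in H$ vanished at $b$, the nonzero sections $\tau^ms$ would vanish there to unbounded order. This is impossible, so $H$ embeds in the fibre $k(t)^2$ at $b$.

By (b), the image is stable under the coordinatewise action of $\rho^2$. Its reduced echelon basis is therefore fixed by $\rho^2$. So if $H\neq0$, there is $s\ne0$ in $H$ with $\tau s=(t-\theta)s$.

Apply Lemma 2.2 with $K=k(B')$, $O=K[t]_{(t-\theta)}$, $\varpi=t-\theta$, $\varsigma=\rho^2$, $\mu=l=1$, and $U$ the matrix of $\tau$. Its hypotheses hold by (a) and Lemma 2.1(d). It gives $s=0$, a contradiction. ∎

## 3. A Frobenius module with divisible classes and no fixed classes

Write $q^4=p^f$, so that $\tau^2$ is $\sigma^f$-linear. The map $\tau$ is an isomorphism along $t=0$. By (S3) we may fix a connected finite étale Galois cover $B'\to B$ on which $\mathcal L|_{t=0}$ has a $\tau$-fixed basis.

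**Lemma 3.1.** *There is $u\in\overline{\mathbb F}_p$, of prime degree $e>f$ over $\mathbb F_p$, such that $\tau^2\beta=(t-u)\beta$ has no nonzero solution in $H^1(B'_{k(t)},\mathcal L)$.*

*Proof.* A nonzero solution spans a simple module over the skew polynomial ring $k(t)[\tau^2]$. If the modules attached to $u$ and $u'$ are isomorphic, then $(t-u)/(t-u')=\sigma^f(g)/g$ for some $g\in k(t)^\times$. Summing orders of vanishing over the $\mathbb F_p$-conjugates of $u$ shows that $u'$ is conjugate to $u$.

A sum of pairwise nonisomorphic simple submodules is direct, and the cohomology group is finite-dimensional over $k(t)$. So only finitely many $u\in\overline{\mathbb F}_p$ admit a nonzero solution. ∎

Fix such a $u$, with minimal polynomial $h\in\mathbb F_p[t]$. Put
$$C=\operatorname{Spec}\mathbb F_p[t,1/h],\qquad S=\{h=0\}+e\cdot\infty,\qquad \Phi=(t-u)^{-1}\tau^2 .$$
The divisor $S$ has support $T\setminus C$. It avoids $0$ and the conjugates of $\theta$. Let
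$$\mathcal M=\bigoplus_{i=0}^{f-1}\sigma^{i*}\mathcal L .$$
Over $B\times C$, define $\sigma^*\mathcal M=\bigoplus_{i=1}^{f}\sigma^{i*}\mathcal L\to\mathcal M$ to be the identity on the summands with $i<f$, and $\Phi:\sigma^{f*}\mathcal L\to\mathcal L$ on the last summand. Let $F$ be the corresponding $\sigma$-linear operator, and put $\Psi=F^{ef}$.

Since $\gcd(e,f)=1$, we have $\Phi^e=h^{-1}\tau^{2e}$. The operator $\Psi$ acts on the $i$-th summand as $\sigma^{i*}(h^{-1}\tau^{2e})$. By Proposition 2.3(a),

$$\Psi\ \text{extends to a map}\ \sigma^{ef*}\mathcal M\to\mathcal M(B\times S),\ \text{invertible near}\ B\times S. \tag{1}$$

Let $M$ be the direct image on $B$ of $\mathcal M|_{B\times C}$. Each $v_i$ is part of a basis of $\mathbb F_p[t]^2$, so $M$ is a locally free $\mathcal O_B$-module, of infinite rank. It carries the injective $p$-linear operator $F$, which commutes with $\Gamma$ and with $\mathbb F_p[C]$.

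The tensor power $M^{\otimes j}$ over $\mathcal O_B$ is the direct image of the vector bundle $\mathcal M^{\boxtimes j}$ on $B\times C^j$. We let $F$ act on it diagonally. Put $A_j=\mathbb F_p[C^j]$, with coordinates $t_1,\dots,t_j$.

**Proposition 3.2.**

(a) *$H^0(B,M^{\otimes j})=0$ for $j\ge1$.*

(b) *$H^1(B,M^{\otimes j})^{F=1}=0$ for $j\ge2$.*

(c) *$H^1(B,M)^\Gamma$ has no nonzero $F$-fixed vector. It contains an infinite-dimensional subspace on which $F^f$ is bijective.*

*Proof.* **(c)** By Proposition 2.3(c), the summand $\mathcal L$ contributes $k[t,1/h]\alpha$. On it,
$$F^f(g\alpha)=\frac{\sigma^f(g)}{t-u}\,\alpha .$$
This operator is bijective. It lowers the degree of the rational function $g$ by one, so it has no nonzero fixed vector. An $F$-fixed vector $(\beta_0,\dots,\beta_{f-1})$ satisfies $\beta_i=F^i\beta_0$ and $F^f\beta_0=\beta_0$. It is therefore zero.

**(a)** We prove the vanishing on $B'$. By the choice of $B'$, the module $M/tM$ is there of the form $\mathcal O_{B'}\otimes_kW$, where $F$ acts bijectively on the $2f$-dimensional space $W$. Such a space has an $F$-fixed basis. So for $j\geq2$ there are $F$-equivariant exact sequences on $B'$
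$$0\to M^{\otimes j}\xrightarrow{\ t_j\ }M^{\otimes j}\to\big(M^{\otimes(j-1)}\big)^{\oplus2f}\to0. \tag{2}$$

A power of $F$ maps each summand of $\mathcal M$ injectively into $\mathcal L$. Hence $H^0(B',M)=0$, by Proposition 2.3(d). By induction and (2), every section of $M^{\otimes j}$ on $B'$ is infinitely divisible by $t_j$, and so is zero.

**(b)** By the vanishing just proved and the Hochschild–Serre sequence, $H^1(B,M^{\otimes j})$ embeds in
$$H_j:=H^1(B',M^{\otimes j}).$$
This is a finitely generated $k\otimes A_j$-module. By (S4), $P_j:=H_j^{F=1}$ is a finitely generated $A_j$-module. We show that for $j\ge2$ it is both torsion and torsion-free.

*Step 1: $P_j$ is torsion for $j\geq1$.* Let $\beta\in P_1$. Its component $\beta_0$ satisfies $\tau^2\beta_0=(t-u)\beta_0$, so it is $k[t]$-torsion by Lemma 3.1. So are the components $\beta_i=F^i\beta_0$. By (S4), $P_1$ is then $A_1$-torsion.

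For $j\ge2$, sequence (2) shows that $t_j$ is injective on $H_j$ and that $H_j/t_jH_j\subset H_{j-1}^{\oplus 2f}$. If $t_j\beta$ is fixed by $F$, then so is $\beta$. Thus $P_j/t_jP_j\subset P_{j-1}^{\oplus2f}$. By induction,
$$\operatorname{rank}_{A_j}P_j\le\operatorname{rank}_{A_{j-1}}(P_j/t_jP_j)=0 .$$

*Step 2: $P_j$ is torsion-free for $j\geq 2$.* Let $\mathbb F\subset k$ be the field with $p^{ef}$ elements. It contains $\theta$, and $\Psi$ is linear over the factorial ring $\mathbb F\otimes A_j$.

Suppose $P_j$ has nonzero torsion. Then some nonzero $\Psi$-fixed class in $H_j$ is killed by an irreducible $g\in\mathbb F\otimes A_j$. Let $Z\subset C^j_{\mathbb F}$ be the hypersurface $g=0$. Since $H^0(B',M^{\otimes j})=0$, the connecting map identifies $H^0(B'\times_{\mathbb F}Z,\mathcal M^{\boxtimes j})$ with the $g$-torsion of $H_j$. So there is a nonzero section $s=\Psi s$, over $B'\times_{\mathbb F}Z$, of one of the summands
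$$\sigma^{m_1*}\mathcal L\boxtimes\dots\boxtimes\sigma^{m_j*}\mathcal L .$$
Put $\theta_i=\theta^{p^{m_i}}$. On the $i$-th factor, the map (1) is invertible except where $t_i=\theta_i$.

Let $\bar Z$ be the normalization of the closure of $Z$ in $T^j_{\mathbb F}$. Since $Z$ is affine of dimension $j-1\geq1$, the effective Cartier divisor $\sum_i\mathrm{pr}_i^*S$ on $\bar Z$ is nonzero. Let $D$ be a prime component, of multiplicity $\mu>0$. Let $R=\mathcal O_{\bar Z,D}$, with valuation $\nu$ and uniformizer $\varpi$.

The image of $D$ in $T^j_{\mathbb F}$ has codimension two, and one of its coordinates lies in $S$. Hence $\nu(t_l-\theta_l)>0$ for at most one index $l$.

Let $b\in B'$ lie over $b_1$. The restriction $s(b)$ to $b\times_{\mathbb F} Z$ is nonzero, since otherwise $s=\Psi^ms$ would vanish along $b\times_{\mathbb F} Z$ to infinite order. Consider the $\varpi$-adic order of $s(b)$, measured in the extension of the bundle over $b\times_{\mathbb F}\operatorname{Spec}R$. If there is no index $l$ as above, then $\Psi$ lowers this order by exactly $\mu$, contradicting $\Psi s=s$.

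So $l$ exists. By Proposition 2.3(b), $\Psi$ changes the order at $b$ by exactly $2e\,\nu(t_l-\theta_l)-\mu$. Therefore $t_l\ne\theta_l$ in $R$, and
$$\mu=2e\,\nu(t_l-\theta_l).$$

Now pass to the generic point of $B'$. Put $K=k(B')$ and $O=K\otimes_{\mathbb F}R$. Let $\varsigma$ act as the $p^{ef}$-th power on $K$ and trivially on $R$. Separating the $l$-th tensor factor from the others, view $s$ as a $2\times2^{j-1}$ matrix over $O[1/\varpi]$. The equation $\Psi s=s$ becomes
$$U\varsigma(s)U'=\varpi^\mu s .$$
Here $U'$ is invertible over $O$, and $U$ is the matrix of $\sigma^{m_l*}\tau^{2e}$ at $t=t_l$.

By Proposition 2.3(a), $\det U$ is divisible by $(t_l-\theta_l)^{4e}$, and hence by $\varpi^{2\mu}$. The reduction $\bar U$ is the value at $t=\theta_l$, and $\bar U\varsigma(\bar U)\ne0$ by Lemma 2.1(d). Lemma 2.2 gives $s=0$, a contradiction. ∎

## 4. A fivefold with finite abelianized fundamental group

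Define
$$\mathcal A=\operatorname{Sym}_{\mathcal O_B}(M)\big/(m^p-Fm:\ m\in M),\qquad G=\operatorname{Spec}_B\mathcal A .$$
The group $\Gamma$ acts on $G$.

Let $\{x_i\}$ be a local basis of $M$. The ideal is generated by the elements $x_i^p-Fx_i$. The products $\prod_i x_i^{d_i}(x_i^p-Fx_i)^{d_i'}$ with all $d_i<p$ form a basis of $\operatorname{Sym}(M)$, because their leading terms do. So the monomials with all exponents less than $p$ form a local basis of $\mathcal A$.

Let $\mathcal A_j$ be the image of $\operatorname{Sym}^{\le j}M$. It is stable under $p$-th powers, and $\mathcal A_1=\mathcal O_B\oplus M$. Put $\mathcal G_j=\mathcal A_j/\mathcal A_{j-1}$. Symmetrization gives an $F$-equivariant map
$$\mathcal G_j\to M^{\otimes j},\qquad m_1\cdots m_j\mapsto\sum_{\pi\in\mathfrak S_j}m_{\pi(1)}\otimes\dots\otimes m_{\pi(j)} .$$
It sends a basis monomial $\prod x_i^{d_i}$ to the unit $\prod d_i!$ times the sum of an orbit of basis tensors. So it is injective, with locally free cokernel.

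**Lemma 4.1.** *The morphism $G\to B$ is smooth, affine and of finite type. For each geometric point $\operatorname{Spec}\Omega\to B$, the fibre $M_\Omega$ is free of rank four over the skew polynomial ring $\Omega[F]$, and $G_\Omega\cong\mathbb A^4_\Omega$.*

*Proof.* The coherent sheaves $M_n=\mathrm{pr}_{B*}\mathcal M(nS)$ exhaust $M$. For large $n$, the quotient $M_n/M_{n-1}$ is the direct image of $\mathcal M(nS)|_{B\times S}$. So (1) gives $M_{n+1}=M_n+\mathcal O_B\Psi(M_n)$ for large $n$. Thus $M$ is generated under $F$ by a coherent subsheaf, and $\mathcal A$ is of finite type.

The ring $\Omega[F]$ is left and right Euclidean. So $M_\Omega$ is the direct sum of a free module and its torsion submodule, which is finite-dimensional over $\Omega$. The torsion submodule is stable under $t$, and $M_\Omega$ is torsion-free over $\Omega[t]$. Hence the torsion submodule is zero.

The rank of $M_\Omega$ is $\dim_\Omega M_\Omega/FM_\Omega$. This is the order of $\det\tau^2$ at $\theta$, which is $4$. It follows that $G_\Omega\cong\mathbb A^4_\Omega$. Since $G\to B$ is flat, it is smooth. ∎

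**Lemma 4.2.** *We have $H^0(G,\mathcal O)=k$ and $H^1(B,M)\subset H^1(G,\mathcal O)$. Moreover $H^1(G,\mathcal O)^\Gamma$ has no nonzero $F$-fixed vector.*

*Proof.* By Proposition 3.2(a), $H^0(B,\mathcal G_j)=0$ for $j\ge1$. So $H^0(G,\mathcal O)=k$, and $H^1(G,\mathcal O)$ is the increasing union of the subspaces $H^1(B,\mathcal A_j)$. The successive quotients embed in the spaces $H^1(B,\mathcal G_j)$. It suffices to show that none of these contains a nonzero $\Gamma$-invariant $F$-fixed vector.

For $j=0$, we have $H^1(B,\mathcal O)^\Gamma=H^1(\mathbb P^1,\mathcal O)=0$. For $j=1$, use Proposition 3.2(c).

Let $j\ge2$. By Proposition 3.2(a) and (b), a fixed class in $H^1(B,\mathcal G_j)$ comes from a unique section $\gamma$ of $M^{\otimes j}/\mathcal G_j$, and $F\gamma=\gamma$. At the geometric generic point, grade $M_\Omega\cong\Omega[F]^4$ by powers of $F$. Then $(M^{\otimes j}/\mathcal G_j)_\Omega$ is graded, and $F$ raises degrees by $j$. So $\gamma$ vanishes at the generic point. As the sheaf is locally free, $\gamma=0$. ∎

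Let $V$ be the smooth locus of the normal quasi-projective variety $G/\Gamma$. It has dimension five.

**Proposition 4.3.**

(a) *$H^0(V,\mathcal O)=k$.*

(b) *$H^1(V,\mathcal O)$ contains an infinite-dimensional subspace on which $F^f$ is bijective.*

(c) *$\pi_1(V)^{\rm ab}$ is finite, of order prime to $p$.*

*Proof.* Let $G^\circ\subset G$ be the preimage of $V$. Its complement has codimension at least two, and $H^i(V,\mathcal O)=H^i(G^\circ,\mathcal O)^\Gamma$. So (a) and (b) follow from (S1), Lemma 4.2 and Proposition 3.2(c).

By (S1), (S2) and Lemma 4.2,
$$H^1_{\text{ét}}(V,\mathbb Z/p)=H^1_{\text{ét}}(G^\circ,\mathbb Z/p)^\Gamma=H^1_{\text{ét}}(G,\mathbb Z/p)^\Gamma=0 .$$
So the pro-$p$ part of $\pi_1(V)^{\rm ab}$ is trivial.

Let $W\to V$ be a connected abelian étale cover of degree prime to $p$. It splits over the geometric generic fibre $\mathbb A^4$ of $V\to\mathbb P^1_z$. Hence $k(W)=k(V)\cdot L$ for an abelian extension $L/k(z)$ of the same degree.

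The generic point of each closed fibre of $G/\Gamma\to\mathbb P^1_z$ lies in $V$. Over the $a_i$ the multiplicity of the fibre divides $q+1$, and elsewhere it is one. As $W\to V$ is étale, the ramification index of $L$ at a point divides this multiplicity. By Kummer theory, $L$ lies in the field generated over $k(z)$ by $(q+1)$-th roots of $(z-a_i)/(z-a_4)$, for $i=1,2,3$. So its degree divides $(q+1)^3$. ∎

## 5. The Künneth formula

This section is independent of the previous ones, and its notation is local to it.

**Proposition 5.1.** *Let $V$ be a normal variety with $H^0(V,\mathcal O)=k$, and let $Y$ be a smooth variety. Let $W\to V\times Y$ be a torsor under a finite group. If the geometric generic fibre of $W\to V$ is connected, then $W_v$ is connected for every $v\in V(k)$.*

*Proof.* We may assume $\dim V>0$ and $\dim Y>0$. Put $K=k(V)$.

*Step 1: reductions.* Replace $Y$ by an affine open subset, embedded in affine space. Suppose $\dim Y\ge2$. By Bertini's theorems [Jo, Thm. 6.3], a general hyperplane section of $Y_{\bar K}$ is smooth and has irreducible preimage in $W_{\bar K}$. Hyperplanes defined over $k$ are Zariski dense among all hyperplanes. Also, $W_v$ is connected if its restriction to such a section is connected. So we may assume that $Y$ is a curve. Let $\bar Y$ be its smooth completion.

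We may replace $V$ by its normalization in a finite extension of $K$. Indeed, a regular function on the normalization has minimal polynomial with coefficients in $H^0(V,\mathcal O)=k$, so it is constant. We may thus assume that $W_K$ has a smooth completion $\bar W_K$ whose boundary points are $K$-rational.

*Step 2: an invariant at each boundary point.* Let $y\in\bar Y\setminus Y$, with uniformizer $z$. Put $O_K=\mathcal O_{\bar Y_K,y}$, and let $\tilde O_K$ be its integral closure in the function field of $W_K$. Let $w_1,\dots,w_m$ be the points over $y$. Since the cover is Galois, they have a common ramification index $e$.

After a further finite extension of $K$, there is $s\in\tilde O_K$ with $(s^e/z)(w_i)=1$ for all $i$. Choose $\epsilon_i\in\tilde O_K$ with value $1$ at $w_i$ and $0$ at the other $w_j$. The elements $\epsilon_is^a$, for $0\le a<e$, form an $O_K$-basis of $\tilde O_K$. The extension is separable, so the discriminant of this basis has the form
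$$\delta_y z^d+(\text{higher powers of }z),\qquad\delta_y\in K^\times .$$

*Step 3: an inequality.* Let $R\supset k$ be a discrete valuation ring with fraction field $K$, uniformizer $\varpi$ and residue field $\kappa$. We claim that
$$\operatorname{ord}_R\delta_y\le0 .$$

Let $O_R$ be the local ring of $\bar Y_R$ at the point $y$ of the closed fibre. It is regular of dimension two, and $O_R/z=R$. Its integral closure $\tilde O_R$ in the function field of $W_K$ is finite and reflexive over $O_R$, hence free. It is étale over $O_R[1/z]$. So its discriminant is a power of $z$ times a unit of $O_R$. Freeness also gives $\tilde O_R[1/z]\cap\tilde O_K=\tilde O_R$.

Filter the $R$-lattice $\tilde O_R/z\subset\tilde O_K/z$ by powers of $s$. The graded pieces are the lattices
$$\Lambda_a=\big\{\big((g/s^a)(w_i)\big)_i:\ g\in\tilde O_R\cap s^a\tilde O_K\big\}\subset K^m,\qquad0\le a<e .$$
For $g\in\tilde O_R\cap s^a\tilde O_K$, the element $g^e/z^a$ lies in $\tilde O_R[1/z]\cap\tilde O_K=\tilde O_R$. Its value at $w_i$ is $(g/s^a)(w_i)^e$, which is therefore integral over $R$. Hence
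$$\Lambda_a\subset R^m .$$

Lifts of bases of the $\Lambda_a$ form an $O_R$-basis of $\tilde O_R$. Modulo $z$, the matrix expressing this basis in terms of the $\epsilon_is^a$ is block triangular. Comparing discriminants gives
$$\operatorname{ord}_R\delta_y=-2\sum_{a}\operatorname{length}_R(R^m/\Lambda_a)\le0 .$$

*Step 4: the case of equality.* Suppose $\operatorname{ord}_R\delta_y=0$, so that $\Lambda_a=R^m$ for all $a$. We find $g\in\tilde O_R$ with $\tilde O_R/g\cong R^m$.

If $e=1$, take $g=z$. If $e>1$, take $g\in\tilde O_R\cap s\tilde O_K$ with $(g/s)(w_i)=1$ for all $i$. Lift the standard basis of $\Lambda_0=R^m$ to elements $\epsilon'_i\in\tilde O_R$. The elements $\epsilon_i'g^a$ form an $R$-basis of $\tilde O_R/z$. Thus $\tilde O_R/(z,g)=R^m$, and the kernel of $\tilde O_R/z\to R^m$ is nilpotent. The element $g^e/z\in\tilde O_R$ maps to $1\in R^m$, so it is a unit. Hence $z\in(g)$, and $\tilde O_R/g=R^m$.

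It follows that $\tilde O_R/(\varpi,g)=\kappa^m$. Let $\bar W_R$ be the normalization of $\bar Y_R$ in the function field of $W_K$. We have shown that the points over $y$ of its closed fibre are regular and $\kappa$-rational. They are therefore smooth points of that fibre.

If equality holds for every boundary point $y$, then $\bar W_R$ is smooth and proper over $R$. Its geometric generic fibre is connected. So its geometric closed fibre is connected and smooth, hence irreducible. The open subset $W_\kappa$ is then geometrically connected.

*Step 5: conclusion.* Apply Step 3 to the local rings of all prime divisors of $V$. It shows that $\delta_y^{-1}$ is a regular function on $V$. Hence $\delta_y\in k^\times$ for every $y$.

Given $v\in V(k)$, choose a discrete valuation ring $R$ of $K$ dominating $\mathcal O_{V,v}$. Step 4 applies to $R$, and shows that $W_\kappa=W_v\otimes_k\kappa$ is connected. ∎

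*Proof of Theorem B.* Assume (1). Let $W\to V\times Y$ be a connected Galois cover with group $H$. Let $K'$ be the algebraic closure of $k(V)$ in $k(W)$, and let $V'$ be the normalization of $V$ in $K'$. The variety $V'\times Y$ is normal, so it equals $W/H'$ for a normal subgroup $H'\subset H$. In particular $V'\to V$ is étale. So the kernel $N$ of $\pi_1(V\times Y)\to\pi_1(V)$ maps into $H'$.

Proposition 5.1 applies to the $H'$-torsor $W\to V'\times Y$. It shows that $\pi_1(v\times Y)$ maps onto $H'$. As $W$ is arbitrary, $\pi_1(v\times Y)\to N$ is surjective. Its composite with the projection to $\pi_1(Y)$ is the identity, and $\pi_1(V\times Y)\to\pi_1(V)$ is split surjective. This gives (2).

Conversely, let $g$ be a nonconstant function on $V$. We may assume $g(v_0)=0$ and $g(v_1)\ne0$. The cover $w^p-w=gx$ of $V\times\mathbb A^1$ splits over $v_0\times\mathbb A^1$ and over $V\times0$, but not over $v_1\times\mathbb A^1$. So (2) fails. ∎

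## 6. Proof of Theorem A

Let $V$ be the fivefold of §4, and put $\Pi=\pi_1(V)$. Let $Z$ be the blow-up of $V\times V$ along the diagonal, and let $\iota$ be the involution exchanging the factors. Since $\iota$ acts by $-1$ on the normal bundle of the diagonal, it fixes the exceptional divisor pointwise.

Let $X_0$ be the smooth locus of the normal quasi-projective variety $Z/\iota$. Let $Z^\circ\subset Z$ be its preimage, with quotient map $\pi:Z^\circ\to X_0$. The complement of $Z^\circ$ has codimension at least two. So we can choose a base point $x\in Z^\circ(k)$ on the exceptional divisor.

**The fundamental group.** Removing the exceptional divisor from $Z^\circ$ leaves an open subset $Z'\subset V\times V$ whose complement has codimension at least two. The map $\pi_1(Z')\to\pi_1(Z^\circ)$ is surjective, and by (S1) its composite with $\pi_1(Z^\circ)\to\pi_1(V\times V)$ is bijective. By Theorem B and Proposition 4.3(a),
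$$\pi_1(Z^\circ,x)\cong\pi_1(V\times V)\cong\Pi\times\Pi ,$$
and $\iota$ exchanges the two factors.

The map $\pi_1(Z^\circ)\to\pi_1(X_0)$ is surjective. To see this, let $X'\to X_0$ be a connected finite étale cover. Every connected component of $X'\times_{X_0}Z^\circ$ surjects onto $X'$. A point of $X'$ over $\pi(x)$ has only one preimage. So there is only one component.

Since $\pi\iota=\pi$, the elements $(\gamma,1)$ and $(1,\gamma)$ have the same image in $\pi_1(X_0)$. The two factors commute, so $\pi_1(X_0)$ is a quotient of $\Pi^{\rm ab}$. By Proposition 4.3(c), it is finite of order prime to $p$.

Let $X\to X_0$ be the universal cover. Then $X$ is a smooth quasi-projective variety of dimension $10$ with $\pi_1(X)=1$. This proves (1). Also $H^0(X,\mathcal O)=k$, because $H^0(X_0,\mathcal O)\subset H^0(Z',\mathcal O)=k$ and $X$ is finite over $X_0$.

**Divisible classes.** The trace $\pi_*\mathcal O_{Z^\circ}\to\mathcal O_{X_0}$, $g\mapsto g+\iota^*g$, commutes with $p$-th powers. So
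$$H^1(V,\mathcal O)\to H^1(X_0,\mathcal O),\qquad\xi\mapsto\operatorname{Tr}(\mathrm{pr}_1^*\xi)$$
commutes with $F$.

This map is injective. The pullback to $Z'$ of the image of $\xi$ is $\mathrm{pr}_1^*\xi+\mathrm{pr}_2^*\xi$. If this class vanishes on $Z'$, it vanishes on $V\times V$ by (S1). Restricting to $V\times\{v\}$ then gives $\xi=0$.

The pullback $H^1(X_0,\mathcal O)\to H^1(X,\mathcal O)$ is also injective, since the degree of the cover is prime to $p$. By Proposition 4.3(b), $H^1(X,\mathcal O)$ therefore contains an infinite-dimensional subspace on which $F^f$ is bijective. This proves (3).

**The stratified bundle.** Choose classes $\xi_n\in H^1(X,\mathcal O)$ with $\xi_0\ne0$ and $F\xi_{n+1}=\xi_n$. Let
$$0\to\mathcal O_X\to E_n\to\mathcal O_X\to0$$
be the extension with class $\xi_n$. Then $F^*E_{n+1}\cong E_n$, so $(E_n)$ is a stratified bundle of rank two. Since $H^0(X,\mathcal O)=k$ and $\xi_0\ne0$, the space $H^0(X,E_0)$ is one-dimensional. Hence $E_0\not\cong\mathcal O_X^2$. This proves (2). ∎
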